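\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\val{\mathrm{val}}

\title{Nested fixpoints in polynomially many queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many queries to a monotone function, given as a black box, are needed to evaluate $d$ nested least and greatest fixpoints of it. Over the lattice $\{0,1\}^n$ the known upper bounds are quasi-polynomial, the known lower bound is almost quadratic, and it has been open whether polynomially many queries suffice. We prove that they do. First, we characterize the value of a nested fixpoint by an exponential family of propagation programs without nesting. Then we run all these programs on one store of persistent constraints, and show that some query always advances a significant share of them, whatever its answer. We obtain $O(h^3\log(2d))$ queries in every lattice of height $h$, finite or not, and $O(n^2\log(nd))$ queries over $\{0,1\}^n$, which is optimal up to logarithmic factors. Our choice of queries takes exponential time. Finally, we show that a super-polynomial lower bound on the time of black-box algorithms would imply $\mathrm P\neq\mathrm{NP}$.
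\end{abstract}

\section{Introduction}

Definitions that mix induction and coinduction lead to expressions such as $\mu z.\nu y.\mu x.f(x,y,z)$, where $f$ is monotone. Model checking the $\mu$-calculus and solving parity games both amount to evaluating such an expression over the lattice $\{0,1\}^n$ \citep{AN01}. Many algorithms for these problems use $f$ only as a black box: they choose arguments and read the result. It is therefore natural to ask how many such queries an expression with $d$ fixpoints requires. A super-polynomial lower bound would exclude this whole class of algorithms from the search for a polynomial method.

Plain iteration uses about $n^d$ queries, and \citet{BCJLM97} and \citet{Seidl96} lowered the exponent to about $d/2$. \citet{Parys13} made the number of queries an object of study, and proved that $\Omega(n^2/\log n)$ queries are necessary already for $d=2$. After the quasi-polynomial algorithm for parity games of \citet{CJKLS17}, \citet{ANP21} showed that $n^{\log_2(d/\log_2 n)+O(1)}$ queries suffice, and \citet{HS21} obtained a quasi-polynomial bound for equation systems over finite lattices. These bounds rest on universal trees, which cannot have polynomial size \citep{CDFJLP19}. Indeed, \citet{ANP21} also prove a quasi-polynomial lower bound for the family of algorithms they consider. For unrestricted algorithms, the gap between almost quadratic and quasi-polynomial has, to our knowledge, remained open.

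Our method has a parallel in the work of \citet{Haemmerle11} on Constraint Handling Rules. He describes programs by a least fixpoint nested in a greatest one, and shows, under confluence and termination assumptions, that this expression need not be evaluated by nested iteration. It is enough to see whether a single fair derivation stays consistent. The constraints that trigger propagation are \emph{persistent}, that is, never consumed, so the order of propagation is free. We treat any depth of nesting. The answers of the black box act as persistent constraints, shared by exponentially many propagation programs. The main ingredient is a schedule that uses the freedom of order to serve many programs with each query. We prove that a nested fixpoint of depth $d$ can be evaluated deterministically with
\begin{itemize}
\item at most $1+16h^3\ln(2d)$ queries in any lattice of height $h$ (Theorem~\ref{thm:height});
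\item at most $1+2n^2\ln((n+1)d)$ queries in $\{0,1\}^n$, reading only one bit of each answer (Theorem~\ref{thm:boolean}).
\end{itemize}
Thus the query complexity is polynomial, and the lower bound of Parys for two fixpoints is tight, up to logarithmic factors, for any number of fixpoints. These are bounds on queries. They do not give a polynomial-time algorithm for parity games.

Section~\ref{sec:prelim} fixes the notation and the model. Section~\ref{sec:semantics} reduces nested fixpoints to propagation. Section~\ref{sec:evaluation} gives the schedule and proves the two bounds. Section~\ref{sec:applications} treats optimality, other lattices and running time, and Section~\ref{sec:conclusion} concludes.

\section{Preliminaries on nested fixpoints}
\label{sec:prelim}

This section presents the expressions to be evaluated and the two kinds of queries that we count.

\subsection{Expressions}

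Throughout, $(L,\le,\wedge,\vee,\bot,\top)$ is a lattice of finite \emph{height} $h\ge1$: its longest chains have $h+1$ elements. It may be infinite, but it is complete. Tuples are ordered componentwise. A monotone $g:L\to L$ has a least fixpoint $\mu x.g(x)$ and a greatest fixpoint $\nu x.g(x)$, and $u\le g(u)$ implies $u\le\nu x.g(x)$ \citep{Tarski55}.

We fix a \emph{prefix} $\eta_1,\dots,\eta_d\in\{\mu,\nu\}$ with $d\geq 1$. It is \emph{alternating} if $\eta_p=\mu$ exactly when $p$ is odd. For a monotone $f:L^d\to L$, put $f_0=f$ and
\[
 f_p(x_{p+1},\dots,x_d)=\eta_p x_p.\,f_{p-1}(x_p,\dots,x_d)\qquad(1\le p\le d).
\]
Each $f_p$ is monotone. The \emph{value} of $f$ is
\[
 \val(f)=f_d=\eta_dx_d.\cdots\eta_1x_1.\,f(x_1,\dots,x_d).
\]
Repeated use of the fixpoint equation gives
\begin{equation}\label{eq:unfold}
 w=f_p(z)\quad\text{implies}\quad w=f_q(w,\dots,w,z)\ \text{ for } 0\le q\le p,
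\end{equation}
where $w$ is repeated $p-q$ times.

\subsection{Query model}

An algorithm knows $L$ and the prefix, but not $f$. A \emph{query} submits a tuple $x\in L^d$ and receives $f(x)$. Each query may depend on the earlier answers. The algorithm is deterministic and must return $\val(f)$ for every monotone $f$. Its cost is the number of queries in the worst case.

We identify $\{0,1\}^n$ with the lattice $2^V$ of subsets of $V=\{1,\dots,n\}$, which has height $n$. In this lattice, a \emph{bit query} submits a pair $(v,x)$ and learns only whether $v\in f(x)$. An upper bound for bit queries is also an upper bound for queries.

\section{Propagation semantics for nested fixpoints}
\label{sec:semantics}

In this section we remove the nesting. We first describe $\val(f)$ by systems of $h$ inequalities, and then read each system as a set of propagation rules.

\subsection{Certificates}

A certificate is a sequence of lattice elements. Its shape says which elements of the sequence may be used to justify each of the others.

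\begin{definition}[Shapes and certificates]
A \emph{shape} of length $m$ is a sequence $s=(s_0,\dots,s_m)$ with $s_0=s_m=d+1$ and $s_j\in\{1,\dots,d\}$ for $0<j<m$. For $1\le i\le m$ and $1\le p\le d$, let
\[
 \iota(i,p)=
 \begin{cases}
  \max\{j<i\mid s_j\ge p\}&\text{if }\eta_p=\mu,\\
  \min\{j\ge i\mid s_j\ge p\}&\text{if }\eta_p=\nu.
 \end{cases}
\]
The $i$-th \emph{row} of a sequence $a=(a_0,\dots,a_m)$ in $L$, equipped with the shape $s$, is
\[
 a[i]=(a_{\iota(i,1)},\dots,a_{\iota(i,d)})\in L^d .
\]
Now let $m=h$. A sequence $a$ with a shape is a \emph{lower certificate} of $f$ if
\[
 a_0=\bot\quad\text{and}\quad a_i\le f(a[i])\ \text{ for }1\le i\le h .
\]
A sequence $b$ with a shape is an \emph{upper certificate} of $f$ if
\[
 b_h=\top\quad\text{and}\quad f(b[i])\le b_{i-1}\ \text{ for }1\le i\le h .
\]
\end{definition}

Unless we say otherwise, shapes have length $h$, so there are $d^{h-1}$ of them. A sequence is \emph{increasing} if $a_0\le\dots\le a_h$; certificates need not be increasing. The two kinds of certificates are dual. One passes from one to the other by reversing the order of $L$, exchanging $\mu$ and $\nu$, and reading the sequence and its shape backwards.

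\begin{example}
For $\nu x_2.\mu x_1.f(x_1,x_2)$ and the shape whose inner entries are all $1$, a lower certificate satisfies $a_i\le f(a_{i-1},a_h)$. It is an inductive derivation of $a_h$ in which $a_h$ itself is available as a coinductive hypothesis.
\end{example}

\begin{example}\label{ex:cycle}
Let $V=\{1,2\}$, $\eta_p=\nu$ and $\eta_q=\mu$. Define $e_{p,q}$ by
\[
 1\in e_{p,q}(x)\iff 2\in x_p,\qquad\qquad 2\in e_{p,q}(x)\iff 1\in x_q .
\]
Equip the sequence $(\emptyset,\{1\},V)$ with the shape given by $s_1=\min(p,q)$. If $q<p$, the images of its two rows are $\{1\}$ and $V$, so it is a lower certificate. If $p<q$, they are $\emptyset$ and $\{1\}$, so it is an upper certificate. By the next theorem, $\val(e_{p,q})$ is $V$ in the first case and $\emptyset$ in the second.
\end{example}

\begin{theorem}[Soundness and completeness of certificates]\label{thm:cert}
Let $f:L^d\to L$ be monotone.
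\begin{enumerate}
\item Every lower certificate $a$ of $f$ satisfies $a_h\le\val(f)$, and every upper certificate $b$ satisfies $\val(f)\le b_0$.
\item There are an increasing lower certificate $a$ and an increasing upper certificate $b$ of $f$, possibly of different shapes, such that $a_h=\val(f)=b_0$.
\end{enumerate}
\end{theorem}

Each part follows from a lemma proved by induction on the nesting. For the first, fix a sequence $a$ with shape $s$. For $0\le p\le d$, a \emph{$p$-block} is a pair $(l,r)$ with $l<r$, $s_l>p$, $s_r>p$, and $s_j\le p$ for $l<j<r$. If $q>p$, the index $\iota(i,q)$ is the same for all $i$ with $l<i\le r$. We call the common tuple $(a_{\iota(i,q)})_{q>p}\in L^{d-p}$ the \emph{context} of the block.

\begin{lemma}\label{lem:sound}
Let $a$ be a lower certificate of $f$, let $(l,r)$ be a $p$-block, and let $z\in L^{d-p}$ be greater than or equal to its context. If $a_l\le f_p(z)$, then $a_i\le f_p(z)$ for $l<i\le r$.
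\end{lemma}

\begin{proof}
By induction on $p$. A $0$-block has the form $(i-1,i)$ and context $a[i]$, and $a_i\le f(a[i])\le f(z)$.

Let $p>0$ and $w=f_p(z)$, so that $w=f_{p-1}(w,z)$. The indices $j$ with $s_j=p$ cut $(l,r)$ into consecutive $(p-1)$-blocks. We treat them from left to right. It thus suffices to show, for one such block $(j,k)$ with $a_j\le w$, that $a_i\le w$ for $j<i\le k$.

If $\eta_p=\mu$, the context of $(j,k)$ is at most $(a_j,z)\le(w,z)$. Since $a_j\le w=f_{p-1}(w,z)$, the induction hypothesis gives the claim.

If $\eta_p=\nu$, let $u=w\vee a_k$. The context of $(j,k)$ is at most $(a_k,z)\le(u,z)$, and $a_j\le w\le f_{p-1}(u,z)$. By the induction hypothesis, $a_i\le f_{p-1}(u,z)$ for $j<i\le k$. The case $i=k$ gives $u\le f_{p-1}(u,z)$. As $w$ is the greatest fixpoint, $u=w$. Hence $a_i\le f_{p-1}(w,z)=w$.
\end{proof}

For the second lemma, let $z\in L^{d-p}$. A \emph{$(p,z)$-chain} from $u$ to $w$ is a sequence $u=a_0<\dots<a_m=w$, where $m\ge0$, with a shape whose inner entries are at most $p$, such that
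\[
 a_i\le f(a_{\iota(i,1)},\dots,a_{\iota(i,p)},z)\qquad(1\le i\le m).
\]

\begin{lemma}\label{lem:complete}
Let $z\in L^{d-p}$, and suppose that $u\le f_q(u,\dots,u,z)$ for all $0\le q\le p$. Then there is a $(p,z)$-chain from $u$ to $f_p(z)$.
\end{lemma}

\begin{proof}
By induction on $p$. Let $w=f_p(z)$. The case $q=p$ of the assumption says that $u\le w$. If $p=0$, take the sequence $(u)$ when $u=w$, and $(u,w)$ otherwise.

Suppose $\eta_p=\nu$. By monotonicity, $u$ satisfies the assumption for $p-1$ and $(w,z)$. So there is a $(p-1,(w,z))$-chain from $u$ to $f_{p-1}(w,z)=w$. The inner entries of its shape are smaller than $p$, so $a_{\iota(i,p)}=w$ for every $i$. It is therefore a $(p,z)$-chain.

Suppose $\eta_p=\mu$. Put $u_0=u$ and $u_{t+1}=f_{p-1}(u_t,z)$. The assumption gives $u_0\le u_1$ and $u_0\le w$. So the sequence increases, stays below $w$, and stops at a fixpoint, which must be the least one. Thus $u_0<\dots<u_k=w$ for some $k\ge0$.

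Each $u_t$ satisfies the assumption for $p-1$ and $(u_t,z)$. For $t=0$ this is given. For $t>0$ and $q\le p-1$, it follows from \eqref{eq:unfold}:
\[
 u_t=f_q(u_t,\dots,u_t,u_{t-1},z)\le f_q(u_t,\dots,u_t,u_t,z).
\]
Hence for each $t<k$ there is a $(p-1,(u_t,z))$-chain from $u_t$ to $u_{t+1}$. Concatenate these chains, and give each junction the entry $p$ in the shape. For a row of the $t$-th piece, the components of index $q<p$ are unchanged, because the junctions have entry at least $q$. The component of index $p$ is the left end $u_t$ of the piece. The result is a $(p,z)$-chain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
By duality we consider only lower certificates. Part 1 is Lemma~\ref{lem:sound} for the $d$-block $(0,h)$. For part 2, Lemma~\ref{lem:complete} with $p=d$ and $u=\bot$ gives a chain from $\bot$ to $\val(f)$. It is strictly increasing, so its length $m$ is at most $h$. If $m=0$, take the constant sequence $\bot$ with any shape. Otherwise, put $h-m$ further copies of $\bot$ in front, and give the positions $1,\dots,h-m$ the entry $d$. The old rows are unchanged and the new inequalities are trivial.
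\end{proof}

Certificates are a form of the progress measures of \citet{Jurdzinski00}, which \citet{HSC16} extended to lattices. That a progress measure needs only a tree with $n$ leaves is the observation behind the algorithm of \citet{JL17}. Starting an inner iteration from an earlier result, as Lemma~\ref{lem:complete} does, goes back to \citet{EL86}. We have given full proofs because we need arbitrary lattices of finite height, and soundness for sequences that are not increasing.

\subsection{Propagation rules}
\label{sec:rules}

For a fixed shape, the inequalities of a lower certificate have a greatest solution, which can be approached from above. Upper certificates can dually be approached from below. We do not know the right shapes, so we consider all of them.

\begin{definition}[States and propagation]
A \emph{state} consists of two sequences $a^s,b^s\in L^{h+1}$ for each shape $s$, both equipped with $s$. Initially $a^s=(\bot,\top,\dots,\top)$ and $b^s=(\bot,\dots,\bot,\top)$. An answer $f(x)=c$ triggers the following rules, for all $s$ and $1\le i\le h$:
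\begin{align*}
 &\text{if } a^s[i]\le x, &&\text{replace } a^s_i \text{ by } a^s_i\wedge c;\\
 &\text{if } x\le b^s[i], &&\text{replace } b^s_{i-1} \text{ by } b^s_{i-1}\vee c.
\end{align*}
A pair of shapes $(s,t)$ is \emph{open} if $a^s_h\not\le b^t_0$.
\end{definition}

The sequences $a^s$ only decrease and the sequences $b^t$ only increase. So a pair that is not open never becomes open again.

\begin{proposition}[Soundness of propagation]\label{prop:propagation}
Consider a state reached by applying the rules, in any order, to answers of $f$. If no pair is open, then $\val(f)=\bigvee_s a^s_h$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a lower certificate of $f$ with shape $s$. Then $\alpha\le a^s$ holds initially. It is preserved, because $a^s[i]\le x$ implies $\alpha_i\le f(\alpha[i])\le f(x)$. Dually, $b^t\le\beta$ for every upper certificate $\beta$ with shape $t$. By Theorem~\ref{thm:cert}, there are therefore shapes $s^*$ and $t^*$ with $b^{t^*}_0\le\val(f)\le a^{s^*}_h$. If no pair is open, then
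\[
 \val(f)\le a^{s^*}_h\le\bigvee\nolimits_s a^s_h\le b^{t^*}_0\le\val(f).\qedhere
\]
\end{proof}

Suppose that we query the rows of all sequences in turn until nothing changes. Every sequence is then a certificate, so no pair is open. This is the counterpart of the result of \citet{Haemmerle11} that one fair derivation suffices. His implementation ensures fairness by serving the oldest persistent constraint first. Here there are exponentially many sequences, and we need a schedule that makes each answer useful to many of them.

\section{Evaluation with persistent constraints}
\label{sec:evaluation}

We now give such a schedule. It rests on a general property of monotone functions, which we apply first to lattices of finite height and then to powerset lattices.

\subsection{Choice of the next query}

In this subsection, $P$ is a partially ordered set and $C$ is a lattice of finite height. We consider monotone functions from $P$ to $C$.

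\begin{definition}[Constraints and goals]
Let $y\in P$ and $u\in C$. A function $g$ satisfies the \emph{lower constraint} $(y,u)$ if $u\le g(y)$. It satisfies the \emph{upper constraint} $(y,u)$ if $g(y)\le u$. We call $y$ the \emph{point} of the constraint and $u$ its \emph{bound}. An \emph{observation} $(x,c)\in P\times C$ \emph{violates}
\begin{itemize}
\item the lower constraint $(y,u)$ if $y\le x$ and $u\not\le c$;
\item the upper constraint $(y,u)$ if $x\le y$ and $c\not\le u$.
\end{itemize}
A \emph{goal} $\pi$ is a finite list of constraints with a weight $w_\pi>0$. Let $k_\pi(x,c)$ be the number of entries of the list that $(x,c)$ violates. For a finite family $\Pi$ of goals, put
\[
 \Phi=\sum_{\pi\in\Pi}w_\pi,\qquad\qquad K(x,c)=\sum_{\pi\in\Pi}w_\pi\,k_\pi(x,c).
\]
The family is \emph{$r$-refutable} if, for every monotone $g:P\to C$, there is a set $X\subseteq P$ of at most $r$ points such that each goal has a constraint violated by some $(x,g(x))$ with $x\in X$.
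\end{definition}

The set $X$ depends on $g$, so an algorithm that does not know $g$ cannot simply query it. The next theorem gives one point that is useful for all functions at once.

\begin{theorem}[Balanced query]\label{thm:balanced}
If a nonempty family of goals is $r$-refutable, then there is $x\in P$ such that $K(x,c)\ge\Phi/r$ for every $c\in C$.
\end{theorem}

The reason is that the least informative answers, chosen separately at each point, fit together into a monotone function.

\begin{lemma}\label{lem:default}
There is a monotone $g:P\to C$ such that $K(x,g(x))=\min_c K(x,c)$ for every $x\in P$.
\end{lemma}

\begin{proof}
We first show that, for $x\le x'$ and all $c,c'\in C$,
\begin{equation}\label{eq:submodular}
 K(x,c\wedge c')+K(x',c\vee c')\le K(x,c)+K(x',c').
\end{equation}
By linearity it is enough to consider a single constraint of weight $1$, and by duality a lower constraint $(y,u)$. Write $[\varphi]$ for $1$ if $\varphi$ holds and $0$ otherwise. There are three cases.
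\begin{itemize}
\item If $y\not\le x'$, both sides are $0$.
\item If $y\le x'$ and $y\not\le x$, the claim is $[u\not\le c\vee c']\le[u\not\le c']$, which holds.
\item If $y\le x$, the claim is $[u\not\le c\wedge c']+[u\not\le c\vee c']\le[u\not\le c]+[u\not\le c']$. When the right side is $0$, we have $u\le c\wedge c'$, so the left side is $0$. When it is $1$, we have $u\le c\vee c'$, so the left side is at most $1$. When it is $2$, there is nothing to prove.
\end{itemize}

The function $K(x,\cdot)$ takes finitely many values, so it has minimizers. As $C$ has finite height, we can choose $g(x)$ minimal among them. Let $x\le x'$, $c=g(x)$ and $c'=g(x')$. We have $K(x',c\vee c')\ge K(x',c')$, so \eqref{eq:submodular} gives $K(x,c\wedge c')\le K(x,c)$. Thus $c\wedge c'$ is a minimizer at $x$. By minimality $c\wedge c'=c$, that is, $g(x)\le g(x')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
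Take $g$ from Lemma~\ref{lem:default}, and let $X$ be the set that refutability provides for $g$. Every goal is violated at least once on $X$, so $\sum_{x\in X}K(x,g(x))\ge\Phi$. Some $x\in X$ therefore satisfies $K(x,g(x))\ge\Phi/r$, and $K(x,c)\ge K(x,g(x))$ for all $c$.
\end{proof}

To prove refutability, we shall use the two extreme ways of extending finitely many observations.

\begin{lemma}\label{lem:extension}
Let $g:P\to C$ be monotone and let $X\subseteq P$ be finite. There are monotone functions $g^+$ and $g^-$ that agree with $g$ on $X$ and have the following property. Among the constraints violated by no $(x,g(x))$ with $x\in X$, the function $g^+$ satisfies the lower ones and $g^-$ satisfies the upper ones.
\end{lemma}

\begin{proof}
Put $g^+(y)=\bigwedge\{g(x)\mid x\in X,\ y\le x\}$. This function is monotone, and it agrees with $g$ on $X$ because $g$ is monotone. If the lower constraint $(y,u)$ is not violated, then $u$ is below every term of this meet. The function $g^-(y)=\bigvee\{g(x)\mid x\in X,\ x\le y\}$ is treated dually.
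\end{proof}

Theorem~\ref{thm:balanced} has several ancestors. For total Boolean functions, short certificates for both outcomes give a shallow decision tree \citep{BI87}. That argument needs conflicting certificates to share a variable. It does not apply here, since our certificates can conflict at distinct but comparable points. In exact learning, \citet{Hegedus95} and \citet{HPRW96} obtain good queries from a certificate of a majority hypothesis, and $g$ plays the role of that hypothesis. Their bounds involve the logarithm of the number of possible functions, which is exponential in our setting, so we count certificates instead. The step from \eqref{eq:submodular} to monotonicity is the argument of \citet{Topkis78}.

\subsection{Lattices of finite height}

We take $P=L^d$ and $C=L$, and return to the states of Section~\ref{sec:rules}. Each open pair $(s,t)$ gives a goal with $2h$ constraints: the lower constraints $(a^s[i],a^s_i)$ and the upper constraints $(b^t[i],b^t_{i-1})$, for $1\le i\le h$. Its weight is $\lambda^{N}$, where $\lambda=1-\frac1{2h}$ and $N$ is the total number of changes made so far to entries of $a^s$ and $b^t$. Pairs that have already been served many times thus count for less. The algorithm is given in Figure~\ref{fig:algorithm}.

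\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.88\textwidth}
Start from the initial state. While some pair is open:
\begin{description}
\item[step 1] Form the goals of the open pairs, and choose $x\in L^d$ that maximizes $\min_c K(x,c)$.
\item[step 2] Query $c=f(x)$.
\item[step 3] Apply simultaneously all rules triggered by this answer, testing their conditions on the state as it was before this step.
\end{description}
Return $\bigvee_s a^s_h$.
\end{minipage}}
\caption{Evaluation in a lattice of finite height.}
\label{fig:algorithm}
\end{figure}

\begin{theorem}[Lattices of finite height]\label{thm:height}
In every lattice of height $h$ and for every prefix of length $d$, the algorithm of Figure~\ref{fig:algorithm} returns $\val(f)$ after at most $1+16h^3\ln(2d)$ queries.
\end{theorem}

\begin{proof}
The output is correct by Proposition~\ref{prop:propagation}. It remains to count the queries.

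\emph{The goals are $2h$-refutable.} Let $g:L^d\to L$ be monotone. Take the two certificates of $g$ given by Theorem~\ref{thm:cert}(2), and let $X$ be the set of their rows, so that $|X|\le 2h$. The functions $g^+$ and $g^-$ of Lemma~\ref{lem:extension} agree with $g$ on $X$. They therefore have the same two certificates, and Theorem~\ref{thm:cert}(1) gives $\val(g^+)=\val(g)=\val(g^-)$. Suppose that the goal of a pair $(s,t)$ is not violated on $X$. Then $a^s$ is a lower certificate of $g^+$ and $b^t$ is an upper certificate of $g^-$. Hence
\[
 a^s_h\le\val(g^+)=\val(g^-)\le b^t_0,
\]
and the pair is not open.

\emph{Each query lowers $\Phi$.} By Theorem~\ref{thm:balanced}, the answer in step 2 satisfies $K(x,c)\ge\Phi/(2h)$. An entry of a sequence changes in step 3 exactly when its constraint is violated. So the weight of a goal $\pi$ is multiplied by $\lambda^k$, where $k=k_\pi(x,c)\le2h$. The function $k\mapsto1-\lambda^k$ is concave and $\lambda^{2h}\le\frac12$, so
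\[
 1-\lambda^k\ge\frac{k}{2h}\,(1-\lambda^{2h})\ge\frac{k}{4h}.
\]
No new pair becomes open. The new total weight is thus at most
\[
 \Phi-\frac{K(x,c)}{4h}\le\Big(1-\frac1{8h^2}\Big)\Phi .
\]

\emph{$\Phi$ cannot become too small.} Initially $\Phi\le d^{2h}$. A pair has $2h$ entries that can change, and each changes at most $h$ times. Since $\lambda^{2h}\ge\frac14$, every open pair has weight at least $\lambda^{2h^2}\ge4^{-h}$. If some pair is open after $T$ queries, then
\[
 4^{-h}\le d^{2h}\,e^{-T/(8h^2)},
\]
which gives $T\le16h^3\ln(2d)$.
\end{proof}

Step 1 is a finite search even when $L$ is infinite. Replace $c$ by the join of those bounds of lower constraints that lie below $c$. The same lower constraints are violated, and no further upper ones, so $K(x,c)$ does not increase. Replace $x$ by the join of those points of lower constraints that lie below $x$. The same lower constraints are violated, and possibly more upper ones, so $K(x,c)$ does not decrease. Both $x$ and $c$ may therefore range over finitely many joins. The algorithm needs only $h$, the prefix, and the operations $\bot,\top,\wedge,\vee,\le$.

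The weights are those of the weighted majority method of \citet{LW94}. The quasi-polynomial algorithms treat the shapes differently: they embed all of them into one universal tree, fixed before any query is made. Our algorithm decides after each answer which shapes to serve, and this is why the lower bounds for universal trees do not constrain it.

\subsection{Powerset lattices}
\label{sec:boolean}

Let $L=2^V$ with $|V|=n$. There are now few increasing sequences. Instead of repairing one sequence for each shape, we can list them all and discard those that are refuted.

\begin{definition}[Candidates]
A \emph{lower candidate} is an increasing sequence $a\in L^{n+1}$ with a shape and with $a_0=\emptyset$. An \emph{upper candidate} is an increasing sequence $b\in L^{n+1}$ with a shape and with $b_n=V$. Their \emph{bit constraints} on a function $f$ are, respectively,
\begin{align*}
 v\in f(a[i])&\quad\text{for }1\le i\le n\text{ and }v\in a_i\setminus a_{i-1},\\
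 v\notin f(b[i])&\quad\text{for }1\le i\le n\text{ and }v\in b_i\setminus b_{i-1}.
\end{align*}
\end{definition}

A candidate has at most one bit constraint for each $v$. It is determined by its shape and by the first index, if any, at which each $v$ appears. So there are $(n+1)^nd^{n-1}$ candidates of each kind.

We now take $C=\{0,1\}$ and $P=V\times L^d$, where $(v,x)\le(v',x')$ means that $v=v'$ and $x\le x'$. Monotone functions $L^d\to L$ correspond exactly to monotone functions $P\to C$, and a bit query yields an observation. The bit constraints are lower constraints with bound $1$ and upper constraints with bound $0$.

The algorithm stores the observations made so far. A candidate \emph{survives} if none of them violates one of its bit constraints. A pair $(a,b)$ of a surviving lower candidate and a surviving upper candidate is \emph{open} if $a_n\not\subseteq b_0$. Each open pair is a goal of weight $1$, made of the bit constraints of $a$ and $b$. While some pair is open, the algorithm asks a bit query that maximizes the smaller of the two values of $K$. At the end it returns the union of the sets $a_n$ over all surviving lower candidates.

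\begin{theorem}[Powerset lattices]\label{thm:boolean}
Over $\{0,1\}^n$ and for every prefix of length $d$, this algorithm returns $\val(f)$ after at most $1+2n^2\ln((n+1)d)$ bit queries.
\end{theorem}

The proof uses the following link between candidates and certificates.

\begin{lemma}\label{lem:bits}
A candidate is a certificate of a monotone function $f$ if and only if $f$ satisfies its bit constraints.
\end{lemma}

\begin{proof}
The bit constraints are part of the defining inclusions, so they are necessary. For the converse, note that $\iota(i,p)$ is nondecreasing in $i$. The rows of an increasing sequence are therefore increasing. If $v\in a_j$, then $v\in a_i\setminus a_{i-1}$ for some $i\le j$, so $v\in f(a[i])\subseteq f(a[j])$. If $v\notin b_{j-1}$, then $v\in b_i\setminus b_{i-1}$ for some $i\ge j$, so $v\notin f(b[i])$ and hence $v\notin f(b[j])$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boolean}]
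\emph{The output is correct.} An observation of $f$ never violates a constraint that $f$ satisfies. So the certificates $a^*$ and $b^*$ of $f$ given by Theorem~\ref{thm:cert}(2) always survive. When no pair is open, every surviving $a$ satisfies $a_n\subseteq b^*_0=\val(f)$, with equality for $a^*$.

\emph{The goals are $n$-refutable.} Let $g$ be monotone, and take its two certificates from Theorem~\ref{thm:cert}(2). The lower one has a bit constraint for each $v\in\val(g)$, and the upper one for each $v\notin\val(g)$. Let $X\subseteq P$ be the set of the $n$ points of these constraints. The functions $g^+$ and $g^-$ of Lemma~\ref{lem:extension} satisfy these constraints too. By Lemma~\ref{lem:bits} and Theorem~\ref{thm:cert}(1), both have the value $\val(g)$. If the goal of a pair $(a,b)$ is not violated on $X$, then $a$ is a certificate of $g^+$ and $b$ is a certificate of $g^-$. Hence $a_n\subseteq\val(g)\subseteq b_0$, and the pair is not open.

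\emph{The count.} Here $\Phi$ is the number of open pairs. By Theorem~\ref{thm:balanced}, each observation made by the algorithm has $K\ge\Phi/n$. An observation concerns a single $v$. It can violate only lower constraints if its answer is $0$, and only upper constraints if its answer is $1$. So it violates at most one constraint of each goal, and at least $\Phi/n$ open pairs disappear. Initially $\Phi\le((n+1)d)^{2n}$. If some pair is open after $T$ queries, then $1\le((n+1)d)^{2n}e^{-T/n}$, which gives $T\le2n^2\ln((n+1)d)$.
\end{proof}

The result closest in spirit is due to \citet{CLY24}. They find an approximate fixpoint of an $\ell_\infty$-contraction with polynomially many queries, also by balanced queries that are not computed efficiently. Their argument is geometric and relies on the contraction property, which is not available here.

\section{Applications}
\label{sec:applications}

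We now use the two theorems to determine the query complexity of $\{0,1\}^n$ up to logarithmic factors. We then turn to other lattices and to running time.

\subsection{The query complexity of nested fixpoints}

For the alternating prefix and $n,d\ge2$, let $Q(n,d)$ and $B(n,d)$ be the optimal numbers of queries and of bit queries over $\{0,1\}^n$. \citet{Parys13} proves that $Q(n,2)=\Omega(n^2/\log n)$. This bound extends to all $d\ge2$, since $f$ may ignore arguments.

\begin{theorem}\label{thm:tight}
For $n,d\ge2$,
\[
 Q(n,d)=\Omega\Big(\frac{n^2}{\log n}+\log d\Big),\qquad B(n,d)=\Omega(n^2+n\log d),
\]
and $Q(n,d)\le B(n,d)=O(n^2\log(nd))$.
\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:boolean}, and the term $n^2/\log n$ is the bound of Parys.

\emph{The terms in $d$.} Consider the functions $e_{p,q}$ of Example~\ref{ex:cycle}, with the other $n-2$ output bits equal to $0$. The first bit of an answer does not depend on $q$, and the second does not depend on $p$. Let $1\le k<k'\le d/2$. If an algorithm receives the same answers on $e_{2k,2k-1}$ and on $e_{2k',2k'-1}$, it also receives them on $e_{2k,2k'-1}$. This is impossible, since the first two functions have the value $\{1,2\}$ and the third has the value $\emptyset$. So there are at least $\lfloor d/2\rfloor$ different sequences of answers. Each query has at most four possible answers, hence $Q(n,d)\ge\log_4\lfloor d/2\rfloor$.

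Now place $\lfloor n/2\rfloor$ such functions on disjoint pairs of bits, each with its own $k$. The value is computed pair by pair. If two choices differ on some pair, the same argument applied to that pair shows that they give different sequences of answers. Hence $B(n,d)\ge\lfloor n/2\rfloor\log_2\lfloor d/2\rfloor$.

\emph{The term $n^2$.} We use functions of $x_1$ alone, whose value is their least fixpoint. Let $n\ge 8$, $m=\lfloor n/4\rfloor$ and $k=\lfloor n/8\rfloor$. For distinct $v_1,\dots,v_t\in V$ with $t\le m$, put $A_i=\{v_1,\dots,v_i\}$ and
\[
 g_t(x)=\begin{cases}
  \{v_i\mid 1\le i\le t,\ A_{i-1}\subseteq x\}&\text{if }|x|\le m,\\
  V&\text{otherwise.}
 \end{cases}
\]
This function is monotone, and its least fixpoint is $A_t$.

In stage $t=0,\dots,m-1$, an adversary answers $k$ bit queries according to $g_t$, and then chooses $v_{t+1}$. Call an earlier query $(v,x)$ \emph{active} if its answer was $0$ and $A_t\subseteq x$. We maintain that all answers agree with $g_t$, and that at most $k$ queries are active when the stage begins. At most $2k\le n/4$ are then active when it ends. So at least $n/2$ elements are neither in $A_t$ nor the first component of an active query. The set $x$ of an active query has at most $n/4$ elements, so it contains at most half of them. By averaging, one of these elements lies in the sets of at most $k$ active queries. Take it as $v_{t+1}$.

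The function $g_{t+1}$ differs from $g_t$ only by turning $0$ into $1$ at points $(v_{t+1},x)$ with $A_t\subseteq x$. No such point has received the answer $0$, so the invariant is preserved. If the algorithm stops within $mk$ queries, say in stage $t$, we choose $v_{t+1}$ in the same way. Then $g_t$ and $g_{t+1}$ both agree with all answers but have different values. Hence $B(n,d)>mk$.
\end{proof}

In particular, $Q(n,d)=n^{2\pm o(1)}$ whenever $2\le d\le 2^{n^{o(1)}}$, and $Q(n,d)=\Theta(\log d)$ for each fixed $n\ge2$. For $d\le3$, the $O(n^2)$ queries of \citet{BCJLM97} remain better than our bound by a logarithmic factor.

\subsection{Other lattices}

Theorem~\ref{thm:height} covers lattices that are neither distributive nor finite. For instance, it gives $O(n^3\log(2d))$ queries for the equivalence relations on $n$ points, and for the subspaces of an $n$-dimensional vector space over any field. The sharper bound extends as follows.

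\begin{corollary}
If a lattice $L$ has an order embedding into $\{0,1\}^n$, then $1+2n^2\ln((n+1)d)$ queries suffice in $L$. This holds for every finite distributive lattice of height $n$.
\end{corollary}

\begin{proof}
Let $\varepsilon$ be the embedding, and put $\rho(S)=\bigvee\{u\mid\varepsilon(u)\subseteq S\}$. The map $\rho$ is monotone and $\rho(\varepsilon(u))=u$. For a monotone $g:L\to L$, the fixpoints of $\varepsilon\circ g\circ\rho$ are exactly the images under $\varepsilon$ of the fixpoints of $g$. So $\varepsilon$ maps the least and greatest fixpoints of $g$ to those of $\varepsilon\circ g\circ\rho$.

Let $f'(S_1,\dots,S_d)=\varepsilon(f(\rho S_1,\dots,\rho S_d))$. By induction on $p$, we get $f'_p(S_{p+1},\dots,S_d)=\varepsilon(f_p(\rho S_{p+1},\dots,\rho S_d))$, and thus $\val(f)=\rho(\val(f'))$. A query to $f'$ costs one query to $f$, so Theorem~\ref{thm:boolean} applies. Finally, by Birkhoff's representation theorem, a finite distributive lattice of height $n$ embeds into the powerset of its $n$ join-irreducible elements.
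\end{proof}

\subsection{Running time of black-box algorithms}

One could still hope to prove that black-box algorithms are slow because choosing their queries is hard. Such a proof would separate $\mathrm P$ from $\mathrm{NP}$.

\begin{corollary}
Over $\{0,1\}^n$,\begin{enumerate}
\item the algorithm of Theorem~\ref{thm:boolean} runs in space polynomial in $n$ and $d$;
\item if $\mathrm P=\mathrm{NP}$, a single deterministic oracle machine computes $\val(f)$, for every monotone oracle $f$, in time polynomial in $n$ and $d$.
\end{enumerate}
\end{corollary}

\begin{proof}
Only the observations need to be stored. Candidates and queries have polynomial size. Given the store, one can test in polynomial time, without the oracle, whether a pair is open and whether an observation violates it. Exhaustive enumeration gives part 1.

The same tests show that $K$ is a $\#\mathrm P$ function of the store and the observation. By \citet{Stockmeyer85}, every $\#\mathrm P$ function $K$ has an approximation $\tilde K$ with $K/2\le\tilde K\le2K$ that is computable in polynomial time with a $\Sigma_2^p$ oracle. If $\mathrm P=\mathrm{NP}$, then $\tilde K$ is computable in polynomial time, and so is a bit query that maximizes the smaller of the two values of $\tilde K$. This query has $K\ge\Phi/(4n)$ for both answers, so the bound on the number of queries grows by a factor of at most $4$. Whether some pair is open, and whether a given $v$ belongs to the output, are questions in $\mathrm{NP}$.
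\end{proof}

\section{Conclusion}
\label{sec:conclusion}

We have shown that nested fixpoints can be evaluated with a number of queries polynomial in the height of the lattice and logarithmic in the depth of nesting. The proof replaces the nesting by many propagation programs that share their answers, and schedules them using the fact that the least informative answers form a monotone function. Over $\{0,1\}^n$ the resulting bound is optimal up to logarithmic factors.

Three questions remain open. The first is the exact order of $Q(n,d)$, and in particular whether $\log d$ must be multiplied by $n^2$. The second is the right exponent of $h$ for general lattices, which lies between $2$ and $3$. The third is whether queries that are balanced up to a polynomial factor can be found in polynomial time. An efficient version of the algorithm of Section~\ref{sec:boolean} would solve parity games in polynomial time, and our results show that the number of queries is no obstacle to it.

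\begin{thebibliography}{99}

\bibitem[Arnold and Niwi\'nski(2001)]{AN01}
Arnold, A. and Niwi\'nski, D. 2001. \emph{Rudiments of $\mu$-Calculus}. Elsevier.

\bibitem[Arnold et~al.(2021)]{ANP21}
Arnold, A., Niwi\'nski, D., and Parys, P. 2021. A quasi-polynomial black-box algorithm for fixed point evaluation. In \emph{Proc. CSL}. LIPIcs, vol. 183.

\bibitem[Blum and Impagliazzo(1987)]{BI87}
Blum, M. and Impagliazzo, R. 1987. Generic oracles and oracle classes. In \emph{Proc. FOCS}.

\bibitem[Browne et~al.(1997)]{BCJLM97}
Browne, A., Clarke, E.~M., Jha, S., Long, D.~E., and Marrero, W. 1997. An improved algorithm for the evaluation of fixpoint expressions. \emph{Theoretical Computer Science} 178.

\bibitem[Calude et~al.(2017)]{CJKLS17}
Calude, C.~S., Jain, S., Khoussainov, B., Li, W., and Stephan, F. 2017. Deciding parity games in quasipolynomial time. In \emph{Proc. STOC}.

\bibitem[Chen et~al.(2024)]{CLY24}
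Chen, X., Li, Y., and Yannakakis, M. 2024. Computing a fixed point of contraction maps in polynomial queries. In \emph{Proc. STOC}.

\bibitem[Czerwi\'nski et~al.(2019)]{CDFJLP19}
Czerwi\'nski, W., Daviaud, L., Fijalkow, N., Jurdzi\'nski, M., Lazi\'c, R., and Parys, P. 2019. Universal trees grow inside separating automata: Quasi-polynomial lower bounds for parity games. In \emph{Proc. SODA}.

\bibitem[Emerson and Lei(1986)]{EL86}
Emerson, E.~A. and Lei, C.-L. 1986. Efficient model checking in fragments of the propositional mu-calculus. In \emph{Proc. LICS}.

\bibitem[Haemmerl\'e(2011)]{Haemmerle11}
Haemmerl\'e, R. 2011. (Co-)Inductive semantics for Constraint Handling Rules. \emph{Theory and Practice of Logic Programming} 11, 4--5.

\bibitem[Hasuo et~al.(2016)]{HSC16}
Hasuo, I., Shimizu, S., and C\^{\i}rstea, C. 2016. Lattice-theoretic progress measures and coalgebraic model checking. In \emph{Proc. POPL}.

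\bibitem[Hausmann and Schr\"oder(2021)]{HS21}
Hausmann, D. and Schr\"oder, L. 2021. Quasipolynomial computation of nested fixpoints. In \emph{Proc. TACAS}.

\bibitem[Heged\H{u}s(1995)]{Hegedus95}
Heged\H{u}s, T. 1995. Generalized teaching dimensions and the query complexity of learning. In \emph{Proc. COLT}.

\bibitem[Hellerstein et~al.(1996)]{HPRW96}
Hellerstein, L., Pillaipakkamnatt, K., Raghavan, V., and Wilkins, D. 1996. How many queries are needed to learn? \emph{Journal of the ACM} 43, 5.

\bibitem[Jurdzi\'nski(2000)]{Jurdzinski00}
Jurdzi\'nski, M. 2000. Small progress measures for solving parity games. In \emph{Proc. STACS}.

\bibitem[Jurdzi\'nski and Lazi\'c(2017)]{JL17}
Jurdzi\'nski, M. and Lazi\'c, R. 2017. Succinct progress measures for solving parity games. In \emph{Proc. LICS}.

\bibitem[Littlestone and Warmuth(1994)]{LW94}
Littlestone, N. and Warmuth, M.~K. 1994. The weighted majority algorithm. \emph{Information and Computation} 108, 2.

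\bibitem[Parys(2013)]{Parys13}
Parys, P. 2013. Some results on complexity of $\mu$-calculus evaluation in the black-box model. \emph{RAIRO Theoretical Informatics and Applications} 47, 1.

\bibitem[Seidl(1996)]{Seidl96}
Seidl, H. 1996. Fast and simple nested fixpoints. \emph{Information Processing Letters} 59, 6.

\bibitem[Stockmeyer(1985)]{Stockmeyer85}
Stockmeyer, L. 1985. On approximation algorithms for \#P. \emph{SIAM Journal on Computing} 14, 4.

\bibitem[Tarski(1955)]{Tarski55}
Tarski, A. 1955. A lattice-theoretical fixpoint theorem and its applications. \emph{Pacific Journal of Mathematics} 5, 2.

\bibitem[Topkis(1978)]{Topkis78}
Topkis, D.~M. 1978. Minimizing a submodular function on a lattice. \emph{Operations Research} 26, 2.

\end{thebibliography}

\end{document}
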